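\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newenvironment{defi}{\medskip\noindent{\sc Definition}. }{\par\medskip}
\newenvironment{nota}{\medskip\noindent{\sc Notation}. }{\par\medskip}
\newenvironment{remk}{\medskip\noindent{\sc Remark}. }{\par\medskip}
\newenvironment{exa}{\medskip\noindent{\sc Example}. }{\par\medskip}
\newenvironment{ques}{\medskip\noindent{\sc Question}. }{\par\medskip}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\cA{\mathcal{A}}
\def\cZ{\mathcal{Z}}
\def\cU{\mathcal{U}}
\def\tM{\widetilde{M}}
\def\DMI{\mathrm{DMI}_\infty}

\begin{document}

\title[Open sets of vanishing Maslov index]{Open sets of vanishing asymptotic Maslov index: a local Cartan--Hadamard theorem}
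\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a Tonelli Hamiltonian flow over a closed $d$-manifold. We prove that if the asymptotic Maslov index vanishes on one non-empty open set, however small, then the orbits of this set minimize the action in the universal cover, and this cover is diffeomorphic to $\R^d$. Hence, over any manifold that is not aspherical, the orbits with conjugate points form an open and dense set. Over a torus, an open set of vanishing index is covered by invariant Lagrangian graphs. For geodesic flows with finite fundamental group, every ball of radius $r$ in the unit bundle contains a geodesic with conjugate points within length $Cr^{-2d-1}$.
\end{abstract}

\maketitle

\section{Introduction and Main Results.}\label{SecIntro}

Let $M$ be a closed connected Riemannian manifold of dimension $d$, let $\tM$ be its universal cover, and let $\pi:T^*M\to M$ be the projection. We fix a Tonelli Hamiltonian $H:T^*M\to\R$, that is, a $C^\infty$ function whose restriction to each fiber is superlinear and has positive definite Hessian. Its flow is denoted by $(\phi_t)$. Measures refer to the Liouville volume.

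Two times $a<b$ are \emph{conjugate} along an orbit if $D\phi_{b-a}$ sends some non-zero vertical vector at time $a$ to a vertical vector. The \emph{asymptotic Maslov index} $\DMI(z)$, which goes back to Ruelle \cite{Ru}, is minus the mean number of conjugate points per unit time along the orbit of $z$. It vanishes on invariant Lagrangian graphs, and more generally on the minimizing orbits of Mather theory. Arnaud, Florio and Roos \cite{AFR} regard its vanishing as a trace of integrability. They show that such traces exist for all conformally symplectic isotopies that twist the vertical, and they give a lower bound for the dimension of the set of zero index.

This paper asks the converse question: when the set of zero index is large, does it really come from minimizing orbits and invariant graphs? A priori, zero index only says that an orbit is a \emph{local} minimizer of the action.

The answer is classical if no orbit at all has conjugate points. Then $\tM$ is diffeomorphic to $\R^d$, by the argument of Cartan and Hadamard. A Riemannian torus with this property is flat (Hopf \cite{Ho}, Burago and Ivanov \cite{BI}), and so is any such Riemannian manifold whose fundamental group has polynomial growth (Croke and Schroeder \cite{CrS}, Lebedeva \cite{Le}). For a Tonelli Hamiltonian over a torus, the phase space is foliated by invariant Lagrangian graphs (Heber \cite{He} for metrics, Arcostanzo, Arnaud, Bolle and Zavidovique \cite{AABZ} in general).

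The only local results known to us concern twist maps of the two-dimensional annulus. Florio and Le Calvez \cite{FLC} prove that points of non-zero index are dense in every periodic inessential open set of finite area. Extending \cite{ChS}, they also prove that a bounded invariant essential annulus of zero index is foliated by invariant curves. Their arguments are planar. Here we obtain local theorems in every dimension and over every closed manifold.

\begin{defi}
Let $\cZ\subset T^*M$ be the set of points whose full orbit has no conjugate points, and let $\cU$ be its interior. The \emph{vertical thickness} of $\cZ$ at $z$ is
\[
\delta(z)=\min\Big(1,\ \inf\big\{|w-z|\ :\ w\in T^*_{\pi(z)}M\setminus\cZ\big\}\Big).
\]
An orbit is a \emph{line} if its projection, lifted to $\tM$, minimizes the action on every compact time interval among the curves with the same endpoints.
\end{defi}

The set $\cZ$ is closed and contains all the lines. It agrees with $\{\DMI=0\}$ up to a null set, and $\cU$ is the largest open set on which $\DMI$ vanishes almost everywhere (Lemma \ref{Lindex}). All our results come from the following estimate, which holds along each individual orbit. Recall that $M$ is \emph{aspherical} if $\tM$ is contractible.

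\begin{theorem}\label{Tkey}
Let $z\in T^*M$. If the orbit of $z$ is not a line, or if $M$ is not aspherical, then
\[
\int_0^{+\infty}\delta(\phi_t z)^2\,dt<+\infty .
\]
\end{theorem}

\begin{cor}\label{Cdense}
Assume that $M$ is not aspherical. Then $\cZ$ is nowhere dense in $T^*M$, and $\cZ\cap T^*_qM$ is nowhere dense in $T_q^*M$ for almost every $q$. In particular, $\DMI<0$ almost everywhere on an open and dense set.
\end{cor}

This applies for instance to every Riemannian metric on a sphere $S^d$, $d\geq2$, with no curvature or genericity assumption. Our main theorem says that one open set of orbits is enough for the conclusion of the Cartan--Hadamard theorem.

\begin{defi}
An \emph{invariant graph} over $M$, or over $\tM$, is the graph of a Lipschitz closed $1$-form on which $H$ is constant.
\end{defi}

Such a Lagrangian graph is invariant under the flow and consists of lines, see Subsection \ref{ssaction}.

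\begin{theorem}\label{TCH}
Assume that $\cU\neq\emptyset$. Then:
\begin{enumerate}
\item every orbit in $\cU$ is a line;
\item $\tM$ is diffeomorphic to $\R^d$;
\item every point of $T^*\tM$ above $\overline{\cU}$ lies on an invariant graph over $\tM$ that projects into $\overline{\cU}$.
\end{enumerate}
\end{theorem}

When the fundamental group is nilpotent, graphs of this kind can be found over $M$ itself. This is a local counterpart of the results of \cite{He,AABZ,Le} quoted above.

\begin{theorem}\label{Ttorus}
Assume that $\cU\neq\emptyset$ and that $\pi_1(M)$ is nilpotent. Then:
\begin{enumerate}
\item $M$ is homotopy equivalent to $\T^d$;
\item every point of $\overline{\cU}$ lies on an invariant graph over $M$ that is contained in $\overline{\cU}$;
\item the smooth $d$-dimensional discs of periodic points have dense union in $\cU$.
\end{enumerate}
\end{theorem}

If $\pi_1(M)$ has polynomial growth, Gromov's theorem allows us to apply Theorem \ref{Ttorus} to a finite cover.

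\begin{cor}\label{CKAM}
If $M=\T^d$, then $\cU$ is the interior of the union of the invariant graphs. Hence, if this union has no interior point in an open set $W$, the orbits with conjugate points fill an open and dense subset of $W$.
\end{cor}

Converse KAM theory excludes invariant graphs by finding conjugate points \cite{MMS}, and an exhaustive criterion is known for twist maps of the annulus \cite{Sta}. Corollary \ref{CKAM} shows that for Tonelli flows on $T^*\T^d$, the points missed by the conjugate point test form a nowhere dense set.

The proof of Theorem \ref{Tkey} is quantitative, and has the following by-product.

\begin{proposition}\label{Peffective}
Let $M$ be a closed Riemannian manifold with finite fundamental group. There is $C>0$ such that every ball of radius $r\leq1$ in the unit tangent bundle contains a vector whose geodesic has two conjugate times in $[0,Cr^{-2d-1}]$.
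\end{proposition}

\begin{exa}
On any manifold of dimension $d\geq 2$, take a metric that is a flat product on an embedded copy of $\T^{d-1}\times(-1,1)$. The geodesics tangent to the tori have no conjugate points. So in Corollary \ref{Cdense} the set $\cZ$ may contain a hypersurface.
\end{exa}

\begin{exa}
The hypothesis $\cU\neq\emptyset$ is satisfied on manifolds to which the classical theory does not apply. The unit tangent bundle of a closed hyperbolic surface has no metric without conjugate points, by \cite{IK}. Give it the metric that reads $y^{-2}(dx^2+dy^2)+(d\theta+y^{-1}dx)^2$ on the universal cover. The form $d(\lambda\theta+\mu\log y)$ has component $\lambda$ along the circle fibers and horizontal norm $\sqrt{\lambda^2+\mu^2}$, so it defines an invariant graph. The images of these graphs by the isometries of the cover contain all the covectors whose horizontal part is longer than their part along the fibers. Hence $\cU\neq\emptyset$.
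\end{exa}

\begin{remk}
Theorem \ref{TCH} does not extend to the dissipative flows of \cite{AFR}. For a geodesic flow with linear friction, each forward orbit runs along a geodesic segment of finite length. The index then vanishes everywhere, whatever $M$ is.
\end{remk}

\begin{ques}
If $M$ is not aspherical, does $\cZ$ have measure zero? We do not prove this. Related questions for twist maps are \cite[Question 1.1]{FLC} and Aubry's completeness conjecture, for which see \cite{SX}.
\end{ques}

Here is the idea behind Theorem \ref{Tkey}. Between a locally minimizing orbit segment and a cheaper curve there is a mountain pass orbit, and this orbit has conjugate points. This is how injectivity of the exponential map is proved in \cite{AABZ}. The difficulty in the local problem is that the mountain pass orbit could be anywhere. We locate it by prolonging the segment. The height of the pass then decreases, at a rate controlled from below by the square of the distance between the final momenta of the two orbits. As the height stays non-negative, these momenta are close most of the time. Differentiating a monotone min-max value with respect to a parameter is an idea of Struwe \cite{Str}, and the monotonicity used here is the one that defines Busemann functions \cite{Bu}.

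\medskip
\noindent{\it Organisation of the paper.} Section \ref{Sprelim} collects standard facts on the index and the action. Theorem \ref{Tkey} is proved in Section \ref{Sminmax}. Section \ref{Sbusemann} studies the Busemann functions of recurrent orbits in $\cU$ and contains the proof of Theorem \ref{TCH}. The remaining statements are proved in Section \ref{Sappli}.

\section{On Maslov index and minimizing orbits}\label{Sprelim}

\begin{nota}
We write $L$ for the Lagrangian of $H$ and $\cA(\sigma)=\int L(\sigma,\dot\sigma)$ for the action. Lifts to $\tM$ keep their names, and $\Gamma=\pi_1(M)$ acts on $\tM$ by deck transformations. An \emph{extremal} is the projection of an orbit. The points of this orbit are the \emph{momenta} of the extremal, and the value of $H$ on them is its \emph{energy}. For $x,y\in\tM$ and $t>0$, $h_t(x,y)$ is the least action of a curve of $\tM$ that joins $x$ to $y$ in time $t$.
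\end{nota}

A point $z$ is \emph{recurrent} if $\phi_{s_n}z\to z$ for some sequence $s_n\to+\infty$. The sublevels of $H$ are compact and invariant. So by Poincar\'e's theorem the recurrent points form a dense $G_\delta$ subset of $T^*M$.

\subsection{Some reminders on the index}
Let $N(z,t)$ be the number of times in $(0,t)$ that are conjugate to $0$ along the orbit of $z$, counted with multiplicity. By the Morse index theorem \cite{Du}, this is the Morse index of the action on $[0,t]$ with fixed endpoints. It is also, up to sign and to a bounded error, the Maslov index of the linearized flow. With the sign convention of \cite{AFR},
\[
\DMI(z)=-\lim_{t\to+\infty}\frac{N(z,t)}{t},
\]
and the limit exists almost everywhere and is invariant under the flow \cite{Ru}. We will also use that the second variation is positive definite on a closed interval that contains no pair of conjugate times, see \cite{CI}. The next lemma is essentially in \cite{CGIP}.

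\begin{lemma}\label{Lindex}
The set $\cZ$ is closed and invariant. We have $\DMI=0$ on $\cZ$, and $\DMI<0$ almost everywhere outside $\cZ$.
\end{lemma}

\begin{proof}
A Morse index is lower semicontinuous, so $O_T=\{N(\cdot,T)\geq1\}$ is open. The complement of $\cZ$ is the union of the sets $\phi_a(O_T)$ over the integers $a$ and $T\geq1$, so $\cZ$ is closed. Variations with disjoint supports are orthogonal for the second variation. Hence $N(z,nT)$ is at least the number of $j\in\{0,\dots,n-1\}$ with $\phi_{jT}z\in O_T$. By Birkhoff's theorem, these $j$ have positive density for almost every $z\in O_T$. The other claims are clear.
\end{proof}

If $\DMI$ vanishes almost everywhere on an open set $W$, then $W\setminus\cZ$ is open and null, so $W\subset\cU$. Since $\cZ$ is closed, $\delta$ is upper semicontinuous. Moreover, if $\delta(z)>0$, the closed disc of center $z$ and radius $\delta(z)$ in the fiber is contained in $\cZ$.

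\subsection{Some reminders on the action}\label{ssaction}
We use the following classical facts, for which we refer to \cite{Fa}.
\begin{enumerate}
\item[(A1)] The function $h$ is continuous and $h_{t+t'}(x,y')\leq h_t(x,y)+h_{t'}(y,y')$. Minimizers exist and are extremals, so they have no corners. Lines have no conjugate points. The lines form a closed set.
\item[(A2)] An extremal of duration $t$ and action at most $Ct$ has energy bounded in terms of $C$.
\item[(A3)] For every $E$ there is $K$ with the following property. Let a minimizer of duration $t\geq1$ and energy at most $E$ join $x$ to $y$, with initial momentum $p$ and final momentum $p'$. Then, in the lifted charts of a fixed finite atlas,
\begin{align*}
h_t(x+v,y)&\leq h_t(x,y)-p\cdot v+K|v|^2,\\
h_t(x,y+v)&\leq h_t(x,y)+p'\cdot v+K|v|^2 .
\end{align*}
\end{enumerate}

Let $u:\tM\to\R$ be $C^{1,1}$ with $H(x,du(x))=E$. Then $L(x,v)\geq du(x)\cdot v-E$, with equality exactly for $v=\partial_pH(x,du(x))$. So the integral curves of this vector field are minimizers. This shows that an invariant graph is invariant and consists of lines.

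\begin{lemma}\label{Lcorner}
For all $E$ and $r>0$ there is $\varepsilon>0$ with the following property. Let $\sigma:[-1,1]\to\tM$ be an extremal of energy at most $E$ on each of $[-1,0]$ and $[0,1]$. If its two momenta at time $0$ are at distance at least $r$, then $h_2(\sigma(-1),\sigma(1))\leq\cA(\sigma)-\varepsilon$.
\end{lemma}

\begin{proof}
Modulo $\Gamma$, these curves form a compact set. On it, $\cA(\sigma)-h_2(\sigma(-1),\sigma(1))$ is continuous and positive by (A1).
\end{proof}

\section{Min-max values along an orbit and proof of Theorem \ref{Tkey}}\label{Sminmax}

In this section we fix $z\in T^*M$ and a lift $(z_t)_{t\in\R}$ of its orbit to $T^*\tM$. We put $\gamma(t)=\pi(z_t)$, and we denote by $\Omega$ the space of loops of $\tM$ based at $\gamma(0)$. A curve $\sigma:[0,s]\to\tM$ from $\gamma(0)$ to $\gamma(s)$ defines an element $\bar\sigma$ of $\Omega$: follow $\sigma$, then come back along $\gamma$.

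\begin{defi}
An \emph{obstruction} of duration $s_0\geq1$ is a smooth family $(\sigma_x)_{x\in X}$ of curves $[0,s_0]\to\tM$ from $\gamma(0)$ to $\gamma(s_0)$, of one of the following two types.
\begin{enumerate}
\item[(I)] $X=[0,1]$, $\sigma_0=\gamma|_{[0,s_0]}$ and $\cA(\sigma_1)<\cA(\sigma_0)$.
\item[(II)] The orbit is a line, $X$ is a sphere of dimension at least $1$, and the map $x\mapsto\bar\sigma_x\in\Omega$ is not homotopic to a constant.
\end{enumerate}
Its \emph{height} is $\Theta=\max_x\cA(\sigma_x)-\cA(\gamma|_{[0,s_0]})\geq0$.
\end{defi}

There is $\kappa>0$, depending only on $H$ and on the energy of $z$, such that for all $s$ and all $w\in T^*_{\gamma(s)}\tM$,
\begin{equation}\label{Ekappa}
H(w)-H(z_s)-(w-z_s)\cdot\dot\gamma(s)\ \geq\ 2\kappa\min(1,|w-z_s|)^2 .
\end{equation}
Indeed $\dot\gamma(s)=\partial_pH(z_s)$, so this follows from Taylor's formula when $|w-z_s|\leq1$, and then from convexity in general. The goal of this section is the following statement.

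\begin{proposition}\label{Pmain}
Assume that there is an obstruction of duration $s_0$ and height $\Theta$. Let $\rho:[s_0+1,T]\to[0,1]$ be measurable. Assume that whenever $\rho(s)>0$ and $w\in T^*_{\gamma(s)}\tM$ satisfies $|w-z_s|\leq\rho(s)$, the orbit of $w$ has no pair of conjugate times in $[-s,0]$. Then
\[
\kappa\int_{s_0+1}^T\rho(s)^2\,ds\leq\Theta .
\]
\end{proposition}

We fix the obstruction and $T$ until the end of its proof. Each $\sigma_x$ is prolonged by $\gamma$ after time $s_0$.

\subsection{Reduction to finite dimension}\label{ssreduction}
Let $C_0=\max(|v|-L)$, and let $C_1$ be such that $\cA(\gamma|_{[0,s]})+\Theta+1\leq C_1s$ for all $s\geq1$. Choose $R$ strictly larger than the speeds of $\gamma$, of the curves $\sigma_x$, and of all the extremals that have speed at most $C_0+C_1$ at some time. This is possible because the energy is conserved.

By \cite{AF} there is a Tonelli Lagrangian $\hat L$ of convex quadratic growth, in the sense of \cite[Section 2.2]{Maz}, that equals $L$ for $|v|\leq R$ and satisfies $\hat L\geq|v|-C_0$. In particular $\hat L\geq \ell|v|^2-C_2$ for some $\ell,C_2>0$. An extremal of $\hat L$ of duration $s$ and action at most $C_1s$ has speed at most $C_0+C_1$ at some time. So it is an extremal of $L$, and $\hat L=L$ near it.

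Let $\hat h$ be the minimal action of $\hat L$ on $\tM$. By \cite[Proposition 3.1]{Maz} and its proof, there is $\varepsilon_0>0$ such that two points $x,y$ at distance less than $\varepsilon_0$ are joined, in any time $t<\varepsilon_0$, by a unique minimizer of $\hat L$, whose second variation is positive definite. By the implicit function theorem, this minimizer and $\hat h_t(x,y)$ depend smoothly on $(t,x,y)$.

A curve of duration $s\leq T$ and $\hat L$-action at most $C_1s$ has $\int|\dot\sigma|^2$ bounded by a constant $C_3$. So its pieces of duration at most $2\tau$ have length at most $\sqrt{2\tau C_3}$. We fix $\tau>0$ so small that:
\begin{itemize}
\item $2\tau<\min(1,\varepsilon_0)$;
\item $2\sqrt{2\tau C_3}$ is less than $\varepsilon_0$ and than the injectivity radius;
\item the pieces of $\gamma$ of duration at most $2\tau$ are minimizers of $\hat L$ (Weierstrass theorem).
\end{itemize}

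For an integer $n\geq s_0/\tau$, a time $s\leq T$ in $I_n=[(n+1)\tau,(n+2)\tau]$ and $\xi=(x_1,\dots,x_n)\in\tM^n$, we set $x_0=\gamma(0)$ and
\[
S_{n,s}(\xi)=\sum_{i=1}^n\hat h_\tau(x_{i-1},x_i)+\hat h_{s-n\tau}(x_n,\gamma(s))-\cA(\gamma|_{[0,s]}).
\]
This function is continuous and has compact sublevels. By the triangle inequality, it is \emph{non-increasing in $s$}. On the region where $S_{n,s}<\Theta+1$, it is smooth in $(s,\xi)$, and $\xi$ determines a broken minimizer $\sigma_{s,\xi}$ from $\gamma(0)$ to $\gamma(s)$ that depends continuously on $(s,\xi)$.

Let $\xi$ be a critical point of $S_{n,s}$ in this region. Then $\sigma_{s,\xi}$ is unbroken, so it is an extremal of $L$. Denote its final momentum by $w(\xi)$. The Hessian of $S_{n,s}$ at $\xi$ is the restriction of the second variation to broken Jacobi fields. Hence $\xi$ is a non-degenerate local minimum if $\sigma_{s,\xi}$ has no pair of conjugate times. The first variation formula and the identity $L(\gamma,\dot\gamma)=z_s\cdot\dot\gamma-H(z_s)$ give
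\begin{equation}\label{Eds}
\begin{split}
\partial_sS_{n,s}(\xi)&=w(\xi)\cdot\dot\gamma(s)-H(w(\xi))-L(\gamma(s),\dot\gamma(s))\\
&\leq-2\kappa\min(1,|w(\xi)-z_s|)^2,
\end{split}
\end{equation}
where the inequality is \eqref{Ekappa}.

\subsection{The min-max value and its monotonicity}
In type (I), let $\xi^j=(\sigma_j(i\tau))_{1\leq i\leq n}$ for $j=0,1$. Then $\xi^0$ is a critical point, $S_{n,s}(\xi^0)=0$ and $S_{n,s}(\xi^1)<0$.

\begin{defi}
A continuous map $F:X\to\{S_{n,s}<\Theta+1\}$ is \emph{admissible} for $(n,s)$ if
\begin{itemize}
\item in type (I), $F(0)=\xi^0$ and $F(1)=\xi^1$;
\item in type (II), $x\mapsto\bar\sigma_{s,F(x)}\in\Omega$ is not homotopic to a constant.
\end{itemize}
We set $m_n(s)=\inf_F\max_XS_{n,s}\circ F$, where $F$ runs over the admissible maps.
\end{defi}

\begin{lemma}\label{Lmonotone}
We have $0\leq m_n\leq\Theta$. The function $m_n$ is non-increasing, and $m_{n+1}\leq m_n$ at the common endpoint of $I_n$ and $I_{n+1}$.
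\end{lemma}

\begin{proof}
The map $F(x)=(\sigma_x(i\tau))_{1\leq i\leq n}$ satisfies $S_{n,s}\circ F\leq\Theta$. The uniform distance between $\sigma_{s,F(x)}$ and $\sigma_x$ is less than the injectivity radius, so $F$ is admissible. Hence $m_n\leq\Theta$.

In type (I), $m_n\geq S_{n,s}(\xi^0)=0$. In type (II), a minimum point of $S_{n,s}$ corresponds to an extremal of $L$. Since the orbit is a line, this gives $S_{n,s}\geq0$.

As $S_{n,s}$ is non-increasing in $s$, an admissible map remains admissible when $s$ increases. So $m_n$ is non-increasing.

Finally, let $s=(n+2)\tau$. Append to $\xi$ the point $\sigma_{s,\xi}((n+1)\tau)$. This operation is continuous and changes neither the broken minimizer nor the value of $S$. It respects $\xi^0$ and $\xi^1$ because $n\tau\geq s_0$. So it sends admissible maps for $(n,s)$ to admissible maps for $(n+1,s)$.
\end{proof}

\subsection{The rate of decrease}

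\begin{lemma}\label{Lrate}
Let $s\in[s_0+1,T)$ and let $n$ be such that $(n+1)\tau\leq s<(n+2)\tau$. For all small enough $t>0$,
\[
m_n(s+t)\leq m_n(s)-\kappa\rho(s)^2\,t .
\]
\end{lemma}

\begin{proof}
Write $S=S_{n,s}$, $m=m_n(s)$ and $\rho=\rho(s)$. By Lemma \ref{Lmonotone} we may assume $\rho>0$.

\smallskip\noindent\emph{First step: almost optimal maps avoid the critical points whose final momentum is close to $z_s$.}
Let $P$ be the set of critical points $\xi$ with $S(\xi)=m$ and $|w(\xi)-z_s|\leq\rho$. It is compact. By the hypothesis on $\rho$ it consists of non-degenerate local minima, so it is finite. Choose disjoint closed balls $B_j\subset\{m\leq S<\Theta+1\}$ around the points of $P$, and $\eta\in(0,1)$ such that $S>m+\eta$ on every $\partial B_j$. The set
\[
Q=\{S\leq m+\eta\}\setminus\bigcup_jB_j
\]
is compact.

Let $F$ be admissible with $S\circ F\leq m+\eta$. The set $F(X)$ is connected and misses the spheres $\partial B_j$. It is not contained in a ball $B_j$. In type (I) this is because $S(\xi^1)<0\leq m$, and in type (II) it is because $B_j$ is contractible. Therefore $F(X)\subset Q$.

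\smallskip\noindent\emph{Second step: deformation on $Q$.}
By \eqref{Eds}, every critical point in $Q\cap\{S=m\}$ satisfies $\partial_sS\leq-2\kappa\rho^2$. So $\nabla S$ does not vanish on the compact set $Q\cap\{S=m,\ \partial_sS\geq-\kappa\rho^2\}$. Hence there is $\lambda>0$ such that
\begin{equation}\label{Elambda}
\partial_sS-\lambda|\nabla S|^2<-\kappa\rho^2
\end{equation}
on $Q\cap\{S=m\}$. By compactness, \eqref{Elambda} also holds on $Q\cap\{|S-m|\leq\eta'\}$ for some $\eta'\in(0,\eta)$.

Put $\psi_t(\xi)=\exp_\xi(-t\lambda\nabla S(\xi))$. Uniformly for $\xi\in Q$,
\[
S_{n,s+t}(\psi_t\xi)=S(\xi)+t\big(\partial_sS-\lambda|\nabla S|^2\big)(\xi)+o(t).
\]
We use \eqref{Elambda} where $S\geq m-\eta'$, and the bound $S+O(t)$ where $S\leq m-\eta'$. We obtain $t_0>0$ such that, for $0\leq t\leq t_0$ and $\xi\in Q\cap\{S\leq m+\eta'\}$,
\begin{equation}\label{Edrop}
S_{n,s+t}(\psi_t\xi)\leq\max(S(\xi),m)-\kappa\rho^2t .
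\end{equation}

Let $\varepsilon\in(0,\eta')$, and let $F$ be admissible for $(n,s)$ with $S\circ F\leq m+\varepsilon$. By the first step, \eqref{Edrop} applies on $F(X)$.

In type (II), the maps $\psi_{t'}\circ F$ take their values in $\{S_{n,s+t'}<\Theta+1\}$ for $0\leq t'\leq t$. They provide a homotopy in $\Omega$, so $\psi_t\circ F$ is admissible for $(n,s+t)$.

In type (I), $\psi_t$ fixes $\xi^0$. We make $\psi_t\circ F$ admissible by appending the arc $\{\psi_{t'}\xi^1:0\leq t'\leq t\}$, run backwards. On this arc,
\[
S_{n,s+t}\leq S(\xi^1)+O(t)\leq m-\kappa\rho^2t,
\]
after reducing $t_0$ independently of $F$.

In both cases $m_n(s+t)\leq m+\varepsilon-\kappa\rho^2t$ for $t\leq t_0$. Since $t_0$ does not depend on $\varepsilon$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Pmain}]
Set $m(s)=m_n(s)$ when $(n+1)\tau\leq s<(n+2)\tau$. Since $2\tau<1$, this defines $m$ on $[s_0+1,T]$. By Lemma \ref{Lmonotone}, $m$ is non-increasing with values in $[0,\Theta]$. By Lemma \ref{Lrate}, $m'\leq-\kappa\rho^2$ almost everywhere. Therefore
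\[
\kappa\int_{s_0+1}^T\rho^2\leq-\int_{s_0+1}^Tm'\leq m(s_0+1)-m(T)\leq\Theta.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{Tkey}}
The conclusion does not change if $z$ is replaced by another point of its orbit.

If the orbit is not a line, we may thus assume that $\gamma$ is not minimizing on some interval $[0,s_0]$ with $s_0\geq1$. As $\tM$ is simply connected, there is a smooth homotopy with fixed endpoints from $\gamma|_{[0,s_0]}$ to a minimizer. This is an obstruction of type (I).

If the orbit is a line and $M$ is not aspherical, then $\pi_k(\Omega)=\pi_{k+1}(\tM)\neq0$ for some $k\geq1$. A smooth representative of a non-zero class gives an obstruction of type (II).

In both cases we apply Proposition \ref{Pmain} with $\rho(s)=\delta(\phi_sz)$ and let $T\to+\infty$. \qed

\section{Busemann functions and proof of Theorem \ref{TCH}}\label{Sbusemann}

\subsection{Orbits in $\cU$ are lines}
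Let $z\in\cU$ be recurrent. There are $r,a>0$ such that $\delta(\phi_tz')\geq r$ for all $z'$ near $z$ and all $t\in[0,a]$. So each return of $z$ to a small neighbourhood contributes at least $ar^2$ to $\int\delta(\phi_tz)^2dt$, and this integral diverges. By Theorem \ref{Tkey}, the orbit of $z$ is a line. Recurrent points are dense and lines form a closed set. This proves assertion (1) of Theorem \ref{TCH}.

\subsection{A small vertical disc covers large compact sets}\label{ssdisc}
We fix a recurrent point $z\in\cU$, with $(z_t)$ and $\gamma$ as in Section \ref{Sminmax}. For $s\geq1$ and $x\in\tM$ we put
\[
b_s(x)=h_s(x,\gamma(s))-\cA(\gamma|_{[0,s]}).
\]

\begin{lemma}\label{Lbusemann}
As $s\to+\infty$, $b_s$ converges locally uniformly to a function $b$. Given a compact set $C\subset\tM$ and $r>0$, for all large $s$, every minimizer of duration $s$ from a point of $C$ to $\gamma(s)$ has final momentum at distance less than $r$ from $z_s$.
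\end{lemma}

\begin{proof}
By the triangle inequality, $b_s$ is non-increasing in $s$. Since $\gamma$ is minimizing on $[-1,s]$, we have $b_s(x)\geq\cA(\gamma|_{[-1,0]})-h_1(\gamma(-1),x)$. So $b_s$ converges pointwise.

From $b_s\leq b_1$ and (A2), the minimizers from $C$ to $\gamma(s)$ have energy bounded independently of $s$. By (A3) the functions $b_s$ are locally equi-Lipschitz, so the convergence is locally uniform.

Suppose that a minimizer from $x\in C$ arrives at distance at least $r$ from $z_s$. Prolong it by $\gamma|_{[s,s+1]}$. Lemma \ref{Lcorner} gives $b_{s+1}(x)\leq b_s(x)-\varepsilon$, with $\varepsilon>0$ independent of $s$ and $x$. For large $s$ this contradicts uniform convergence.
\end{proof}

Choose $s_n\to+\infty$ with $\phi_{s_n}z\to z$. After discarding finitely many $n$, there is $r>0$ such that the open disc $D_n\subset T^*_{\gamma(s_n)}\tM$ of center $z_{s_n}$ and radius $r$ projects into $\cU$. Define
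\[
e_n:D_n\to\tM,\qquad e_n(w)=\pi(\phi_{-s_n}w).
\]

\begin{proposition}\label{Pembed}
The map $e_n$ is a diffeomorphism onto an open set. Every compact set $C\subset\tM$ is contained in $e_n(D_n)$ for large $n$, and $\sup_{x\in C}|e_n^{-1}(x)-z_{s_n}|\to0$.
\end{proposition}

\begin{proof}
The orbits through $D_n$ have no conjugate points, so $e_n$ is a local diffeomorphism. These orbits are lines. Suppose that two distinct ones project to the same point at time $0$ and at time $s_n$. Following the first on $[0,s_n]$ and the second on $[s_n,s_n+1]$ would give a minimizer with a corner. So $e_n$ is injective. The remaining claims follow from Lemma \ref{Lbusemann}.
\end{proof}

A smooth manifold in which every compact set lies in an open subset diffeomorphic to $\R^d$ is itself diffeomorphic to $\R^d$. This is the Brown--Stallings theorem, see \cite{Mi}. Assertion (2) of Theorem \ref{TCH} follows.

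\subsection{Regularity of the Busemann function}

\begin{proposition}\label{Pgraph}
The graph of $-db$ is an invariant graph over $\tM$. It contains $z_0$ and projects into $\overline{\cU}$. The Lipschitz constant of $db$ is bounded in terms of an upper bound for $H(z)$.
\end{proposition}

\begin{proof}
Fix $x\in\tM$. For large $n$, let $p_n=\phi_{-s_n}(e_n^{-1}(x))\in T^*_x\tM$. This point projects into $\cU$, and $H(p_n)\to H(z)$ by Proposition \ref{Pembed}. By (A3),
\[
b_{s_n}(x+v)\leq b_{s_n}(x)-p_n\cdot v+K|v|^2 .
\]
Let $y=\pi(\phi_{-1}p_n)$. The orbit of $p_n$ is minimizing on $[-1,s_n]$, so
\[
h_1(y,x)+b_{s_n}(x)\leq h_1(y,x+v)+b_{s_n}(x+v).
\]
Applying (A3) to $h_1$ gives $b_{s_n}(x+v)\geq b_{s_n}(x)-p_n\cdot v-K|v|^2$. If $p$ is a limit point of $(p_n)$, we obtain
\[
|b(x+v)-b(x)+p\cdot v|\leq K|v|^2,
\]
where $K$ depends only on an upper bound for $H(z)$.

Thus $-db(x)=p$. This covector has energy $H(z)$ and projects into $\overline{\cU}$. Since the last estimate holds at every $x$, the function $b$ is $C^{1,1}$, and the Lipschitz constant of $db$ is controlled by $K$, see \cite{Fa}. Finally, $p_n=z_0$ when $x=\gamma(0)$.
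\end{proof}

Every point of $\overline{\cU}$ is a limit of recurrent points of $\cU$. By Ascoli's theorem, a subsequence of the corresponding graphs converges locally uniformly, and the limit is an invariant graph that projects into $\overline{\cU}$. This proves assertion (3) and ends the proof of Theorem \ref{TCH}. \qed

\section{Applications and proofs of the remaining results}\label{Sappli}

\subsection{Proof of Corollary \ref{Cdense}}
By Theorem \ref{Tkey}, the time average of $\delta^2$ vanishes along every orbit. Birkhoff's theorem on the sublevels of $H$ then gives $\delta=0$ almost everywhere. The trace of $\{\delta>0\}$ on $T^*_qM$ is the interior of $\cZ\cap T^*_qM$ in this fiber. By Fubini's theorem it is null, hence empty, for almost every $q$. In particular $\cU=\emptyset$. The last assertion follows from Lemma \ref{Lindex}. \qed

\subsection{Cohomology classes attached to the orbits of $\cU$}
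Let $G\cong\Z^j$ be a central subgroup of $\Gamma$. For $z\in T^*M$ with lifted extremal $\gamma$, for $k\in G$ and for $a<a'$, put
\[
\Delta_z(k;a,a')=h_{a'-a}(\gamma(a),k\gamma(a'))-\cA(\gamma|_{[a,a']}).
\]
Since $k$ is central, this does not depend on the lift. It is continuous in $z$.

\begin{defi}
We denote by $\Lambda(z)$ the set of homomorphisms $c:G\to\R$ such that $c(k)\leq\Delta_z(k;a,a')$ for all $k\in G$ and all $a<a'$.
\end{defi}

The map $\Lambda$ is constant along orbits and has a closed graph. It is locally bounded, as one sees by taking for $k$ the generators of $G$ and their inverses. So it is upper semicontinuous with compact values. The next proof uses a familiar device of Mather theory \cite{Mat}: a gain of action can be repeated at each return of the orbit.

\begin{lemma}\label{Llabel}
For every $z\in\cU$, the set $\Lambda(z)$ is not empty.
\end{lemma}

\begin{proof}
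Since $\Lambda$ is locally bounded with closed graph, we may assume that $z$ is recurrent. Let $f(k)=\inf_{a<a'}\Delta_z(k;a,a')\in[-\infty,+\infty)$. The orbit is a line, so $f(1)=0$.

Let $a_1<a_1'<a_2<a_2'$. Go from $\gamma(a_1)$ to $k_1\gamma(a_1')$ by a minimizer, follow $k_1\gamma$ until time $a_2$, and go to $k_1k_2\gamma(a_2')$ by a minimizer. This gives
\[
\Delta_z(k_1k_2;a_1,a_2')\leq\Delta_z(k_1;a_1,a_1')+\Delta_z(k_2;a_2,a_2').
\]
By recurrence, any interval can be translated arbitrarily far to the right with an arbitrarily small change of $\Delta_z(k_2;\cdot,\cdot)$. Hence $f(k_1k_2)\leq f(k_1)+f(k_2)$. Taking $k_2=k_1^{-1}$ shows that $f$ is finite.

The function $\bar f(k)=\lim_n f(k^n)/n$ satisfies $-f(k^{-1})\leq\bar f(k)\leq f(k)$. It is subadditive and positively homogeneous, so it extends to a sublinear function on $G\otimes\R$. By the Hahn--Banach theorem it dominates a linear form $c$, and $c\in\Lambda(z)$.
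\end{proof}

\subsection{Proof of Theorem \ref{Ttorus} and Corollary \ref{CKAM}}
By Theorem \ref{TCH}, $M$ is aspherical, so $\Gamma$ is torsion free.

\medskip\noindent\emph{Proof of (1).}
Suppose that $\Gamma$ is not abelian. The last non-trivial term of its lower central series contains a commutator $k=[g,g']\neq1$. This element is central, so $k^{n^2}=[g^n,g'^n]$. Hence $k^{\pm n^2}$ moves any given point of $\tM$ by $O(n)$.

Take for $G$ the group generated by $k$. For $z\in\cU$, the distance from $\gamma(0)$ to $k^{\pm n^2}\gamma(n)$ is $O(n)$. So every $c\in\Lambda(z)$ satisfies
\[
\pm n^2c(k)\leq\Delta_z(k^{\pm n^2};0,n)\leq O(n),
\]
and $c=0$. By Lemma \ref{Llabel},
\begin{equation}\label{Ezero}
\Delta_z(k^{\pm1};a,a')\geq0\qquad\text{for all }z\in\cU\text{ and }a<a'.
\end{equation}

Fix $x\in\tM$. Proposition \ref{Pembed} provides $s>0$ and two extremals $\sigma,\sigma'$, whose orbits project into $\cU$, with $\sigma(0)=x$, $\sigma'(0)=kx$ and $\sigma(s)=\sigma'(s)$. By \eqref{Ezero} for $\sigma$,
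\[
\cA(\sigma|_{[0,s]})\leq h_s(x,k^{-1}\sigma(s))=h_s(kx,\sigma'(s))=\cA(\sigma'|_{[0,s]}).
\]
Consider the curve that follows $\sigma$ on $[0,s]$ and $\sigma'$ on $[s,s+1]$. By the last inequality and by \eqref{Ezero} for $\sigma'$, its action is at most
\[
\cA(\sigma'|_{[0,s+1]})\leq h_{s+1}(kx,k\sigma'(s+1))=h_{s+1}(x,\sigma'(s+1)).
\]
So this curve is a minimizer and has no corner. Then $\sigma=\sigma'$ and $x=kx$, a contradiction.

Thus $\Gamma$ is free abelian. Since $M$ is closed, aspherical and of dimension $d$, it is homotopy equivalent to $\T^d$.

\medskip\noindent\emph{Proof of (2).}
We now take $G=\Gamma$. By Fort's theorem \cite{Fo}, an upper semicontinuous map from a Baire space to the non-empty compact subsets of a Euclidean space is lower semicontinuous on a residual set. So the points $z\in\cU$ that are recurrent, and at which $\Lambda|_{\cU}$ is lower semicontinuous, are dense in $\cU$. Fix such a point $z$ and $c\in\Lambda(z)$. We use the notation of Subsection \ref{ssdisc}.

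Let $x\in\tM$. By Proposition \ref{Pembed}, the projection of $e_n^{-1}(x)$ to $T^*M$ tends to $z$. So there are $c_n\to c$ with $c_n$ in the image of this projection by $\Lambda$. The corresponding extremal goes from $x$ to $\gamma(s_n)$ in time $s_n$ and is minimizing. Hence, for every $k\in\Gamma$,
\[
h_{s_n}(k^{-1}x,\gamma(s_n))=h_{s_n}(x,k\gamma(s_n))\geq h_{s_n}(x,\gamma(s_n))+c_n(k).
\]
In the limit, $b(k^{-1}x)\geq b(x)+c(k)$ for all $x$ and $k$. Replacing $(x,k)$ by $(k^{-1}x,k^{-1})$ shows that equality holds.

So $db$ is $\Gamma$-invariant, and the graph of Proposition \ref{Pgraph} descends to an invariant graph over $M$. It passes through $z$ and is contained in $\overline{\cU}$. Ascoli's theorem extends the conclusion to all the points of $\overline{\cU}$.

\medskip\noindent\emph{Proof of (3).}
By (2), every orbit in $\cU$ lies on a graph over $M$. So an orbit of $\cU$ that meets the same fiber at times $0$ and $s$ is $s$-periodic. This observation is used in the same way in \cite{Ar}.

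Let $z\in\cU$ be recurrent, and let $C\subset\tM$ be a compact set with $\Gamma C=\tM$. Write $\gamma(s_n)=k_nx_n$ with $x_n\in C$ and $k_n\in\Gamma$. For large $n$, the orbit of $e_n^{-1}(x_n)$ joins $x_n$ to $k_nx_n$ in time $s_n$. So it projects to a periodic orbit of $\cU$. By Proposition \ref{Pembed}, these periodic orbits accumulate on $z$.

The times $0$ and $s_n$ are not conjugate. So for $x$ near $x_n$, the implicit function theorem gives a nearby orbit from $x$ to $k_nx$ in time $s_n$, which depends smoothly on $x$. These orbits also project into $\cU$, hence to periodic orbits. Their final points form a smooth $d$-dimensional disc. \qed

\begin{proof}[Proof of Corollary \ref{CKAM}]
The union of the invariant graphs is contained in $\cZ$, and it contains $\cU$ by Theorem \ref{Ttorus}. So its interior is $\cU$. If $W\cap\cU=\emptyset$, then $W\setminus\cZ$ is open and dense in $W$.
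\end{proof}

\subsection{Proof of Proposition \ref{Peffective}}
Take $H=\frac12|p|^2$ and identify vectors with covectors. Let $\Sigma$ be the unit bundle, with its Sasaki metric and its normalized Liouville measure $\mu$.

Let $s_0=1+\operatorname{diam}\tM$. No unit speed geodesic of $\tM$ is minimizing on $[0,s_0]$, so each $z\in\Sigma$ has an obstruction $(\sigma_x)$ of type (I) and duration $s_0$. For $z'$ near $z$, choose diffeomorphisms $\Psi_t$ of $\tM$, $C^1$-close to the identity in space and time, that carry the geodesic of $z$ to the geodesic of $z'$. The curves $t\mapsto\Psi_t(\sigma_x(t))$ form an obstruction for $z'$ of almost the same height. By compactness of $\Sigma$, the heights can be bounded by one constant $\Theta$.

Let $W\subset\Sigma$ be a ball of radius $r\leq1$, and let $W'$ be the concentric ball of radius $r/2$. Suppose that no point of $W$ has a pair of conjugate times in $[-2T,0]$. Let $w_0\in W'$, and let $w$ be in the same fiber with $|w-w_0|\leq r/4$. Then $w/|w|\in W$ and $|w|\leq2$, so $w$ has no pair of conjugate times in $[-T,0]$.

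Proposition \ref{Pmain} therefore applies to every $z\in\Sigma$, with $\rho(s)=\frac r4\mathbf 1_{W'}(\phi_sz)$. It gives
\[
\int_0^T\mathbf 1_{W'}(\phi_sz)\,ds\leq s_0+1+\frac{16\,\Theta}{\kappa r^2}.
\]
Integrating over $z$ with respect to the invariant measure $\mu$, we get $T\mu(W')\leq C'r^{-2}$. Since $\mu(W')$ is at least a constant times $r^{2d-1}$, it follows that $T\leq C''r^{-2d-1}$. The isometry $w\mapsto-w$ of $\Sigma$ reverses time, and this gives the statement for positive times. \qed

\end{document}
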